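\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\title{Instability of table-top internal solitary waves on a thin pycnocline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
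\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that broad (``table-top'') internal solitary waves on a thin, smooth pycnocline are linearly and nonlinearly unstable solutions of the two-dimensional Euler equations in the Boussinesq approximation. We construct these waves from a pair of two-layer bores, and show that the linearized equations have arbitrarily many unstable eigenvalues once the wave is wide enough. This holds however small the amplitude, and although Kelvin-Helmholtz disturbances are swept out of the wave. The instability is a feedback loop, closed by an evanescent mode that carries a signal from the rear of the wave to its front. The main difficulty is to show that the two modes are actually coupled. We deduce this from the position of a branch point of the dispersion relation.
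\end{abstract}

\section{Introduction}

\subsection{Motivation}

This work concerns the stability of internal solitary waves traveling along a pycnocline, the thin layer across which the density of the ocean varies most rapidly~\cite{HM}. When the speed of such a wave approaches its maximal value, the wave stops growing and widens instead, until it consists of two bores joined by a long plateau~\cite{TVB}. Duch\^ene, Nilsson and Wahl\'en~\cite{DNW} constructed the small solitary waves of a class of bilayer Green-Naghdi systems, and checked numerically that such systems reproduce the ``table-top'' waves of the Euler equations. They left stability open, and drew attention to a puzzle: the shear created by a wave produces Kelvin-Helmholtz instabilities, and yet observed waves are robust.

Without surface tension, the initial-value problem for a sharp interface is ill-posed. We therefore ask the question for a smooth stratification, and for the Euler equations themselves, in the Boussinesq approximation:
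\begin{equation}\label{Euler}
\partial_t\bu+\bu\cdot\nabla\bu+\nabla p=b\,\be_y,\qquad \partial_tb+\bu\cdot\nabla b=0,\qquad \Div\bu=0 .
\end{equation}
Here $b$ is the buoyancy, and the fluid fills the channel $S=\RR\times(0,2)$, whose walls are impermeable.

Shear instability does not by itself make the wave unstable. A solitary wave outruns all linear waves, so that a disturbance is amplified during a finite time and then left behind. This convective behavior is described in~\cite{ACT}, and the resulting transient growth is computed in~\cite{PHW}. On the other hand, experiments show that breaking depends on the length of the sheared region~\cite{Fructus}, and spontaneous or global instabilities have been discussed on the basis of simulations~\cite{PHW16,XSD}. Klaiber~\cite{Klaiber} asked whether the instabilities seen in computations correspond to unstable eigenvalues. The theorems we know of concern other waves: small interfacial waves with strong surface tension~\cite{CW}, steep surface waves~\cite{Lin} and plane internal waves~\cite{BFM}. To our knowledge, no solitary wave of a continuously stratified fluid has been proved unstable. We obtain three results:
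\begin{enumerate}
\item Every two-layer bore generates table-top waves for all sufficiently thin pycnoclines;
\item These waves have unstable eigenvalues, whose number tends to infinity with the width;
\item They are orbitally unstable in $L^2$, under perturbations that are small in any given Sobolev norm.
\end{enumerate}

The mechanism is the following. On the plateau, of length $2L$, a perturbation proportional to $e^{\lambda t}$ is a sum of modes $e^{\nu x}$. A Kelvin-Helmholtz mode $\nu_2$ grows on its way to the rear of the wave. There it excites an evanescent mode $\nu_1$, which decays on its way back to the front, where it excites the first mode again. The gain of this loop is a multiple of $e^{2(\nu_2-\nu_1)L}$, so that eigenvalues should accumulate where $\Re\nu_1=\Re\nu_2$. This principle is due to Kulikovskii~\cite{Kul}. For pulses governed by ordinary differential equations it was proved, under a generic coupling hypothesis, by Sandstede and Scheel~\cite{SS} and Nii~\cite{Nii}.

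There are two obstacles to applying it here. First, the linearized Euler equations mix ellipticity and transport, and become singular as the pycnocline shrinks. We write them in isopycnal coordinates, in a form that makes sense when the stratification is a measure. Second, the coupling hypothesis has to be verified, while the bore is not explicit and the coupling is expected to be exponentially small in the frequency. We continue the coupling coefficient analytically along the dispersion curve of the plateau, on which $\nu_1$ and $\nu_2$ are joined through a branch point with $\lambda<0$. An elementary inequality shows that this point is reached before any singularity due to the fluid ahead of the wave. Thus if the coupling vanished, so would the Evans function of the bore, which is not the case.

Our instability theorems apply to bores of any amplitude, but we prove the existence of bores only when the pycnocline is close to mid-depth. We do not estimate the width at which the instability sets in, and we make no claim about narrow waves.

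\subsection{The eigenvalue problem}\label{S.setting}

We work in the frame of the wave, in units such that $(\bu,b)=(\be_x,\Lambda B(y))$ far from it. Here $B'=N^2\geq0$ has integral one, $\Lambda$ is the inverse square of the wave speed, and the fluid comes from $x=-\infty$. The steady flow $\bU=(z_y,-z_x)$, $\bar b=\Lambda B(z)$ solves~\eqref{Euler} if its stream function $z$ satisfies the Dubreil-Jacotin-Long equation
\begin{equation}\label{DJL}
\Delta z=\Lambda N^2(z)(y-z),\qquad z=y\ \text{ on }\partial S .
\end{equation}
When $z_y>0$ we use $(x,z)\in S$ as coordinates, write $y=Y(x,z)$, and set
\[h=Y_z,\qquad u=1/h,\qquad w=Y_x/h,\qquad q^2=u^2+w^2 ,\]
so that $\bU=(u,w)$. With $\mu=N^2\dd z$, equation~\eqref{DJL} becomes
\begin{equation}\label{steady}
w_x-\tfrac12(q^2)_z+\Lambda(Y-z)\mu=0,\qquad Y=z\ \text{ on }\partial S .
\end{equation}
This makes sense for any probability measure $\mu$ on $[0,2]$, and Dirac masses describe two-layer fluids. We denote by $\nabla_*f=(f_x-wf_z,uf_z)$ the Eulerian gradient. The linearization of~\eqref{steady} is $-\cL$, where $\cL$ is the operator associated with the bilinear form
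\[Q(f,g)=\iint u\,\nabla_*f\cdot\nabla_*g\dd x\dd z-\Lambda\iint fg\dd x\dd\mu .\]

A time-dependent flow with $b=\Lambda B(z)$ is described by one function $\Xi(t,x,z)$ vanishing on the walls, through $Y=z+\Xi_x$, $hu=1-\Xi_{tz}$ and $w=Y_t+uY_x$. The last two equations in~\eqref{Euler} then hold identically, and the curl of the first one reads
\[\partial_z(\mathfrak a+Y_x\mathfrak c)-\partial_x(h\mathfrak c)=\Lambda N^2Y_x,\qquad \mathfrak a=u_t+uu_x,\quad \mathfrak c=w_t+uw_x .\]
We perturb a steady flow by adding $e^{\lambda t}X(x,z)$ to $\Xi$, and set $D=\lambda+u\partial_x$, $D'=-\lambda+u\partial_x$. The variations of $u,w,\mathfrak a,\mathfrak c$ are
\[\dot u=-uDX_z,\qquad \dot w=DX_x-wDX_z,\qquad D\dot u+u_x\dot u,\qquad D\dot w+w_x\dot u .\]
Multiplying the linearized equation by a test function $-\Phi$ and integrating by parts gives
\[\iint uDX_z\,D'\Phi_z+h\dot w\,(D'\Phi_x-wD'\Phi_z)-\lambda w_x(X_x\Phi_z-X_z\Phi_x)\dd x\dd z-\Lambda\iint X_x\Phi_x\dd x\dd\mu=0 .\]
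After one more integration by parts in the term containing $w_x$, the left-hand side is
\begin{equation}\label{form}
a_\lambda(X,\Phi)=Q(X_x,\Phi_x)+\lambda\, a^{(1)}(X,\Phi)-\lambda^2a^{(2)}(X,\Phi),
\end{equation}
where
\begin{align*}
a^{(1)}(X,\Phi)&=\iint q^2(X_z\Phi_{xz}-X_{xz}\Phi_z)+(X_x\Phi_{xx}-X_{xx}\Phi_x)+2w(X_{xx}\Phi_z-X_z\Phi_{xx})\dd x\dd z,\\
a^{(2)}(X,\Phi)&=\iint h\,\nabla_*X\cdot\nabla_*\Phi\dd x\dd z .
\end{align*}
We denote by $A(\lambda)$ the operator associated with $a_\lambda$. Its coefficients involve only $\nabla Y$ and $\Lambda\mu$. For a smooth flow, a solution of $A(\lambda)X=0$ provides a solution of the linearization of~\eqref{Euler}, whose stream function and buoyancy are $e^{\lambda t}$ times
\begin{equation}\label{back-to-Euler}
-DX\qquad\text{and}\qquad-\Lambda N^2uX_x .
\end{equation}
Finally, writing $\check X(x,z)=X(-x,z)$ and displaying the dependence on $Y$, one has
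\begin{equation}\label{reflection}
a_\lambda^{Y}(X,\Phi)=a_\lambda^{\check Y}(\check\Phi,\check X).
\end{equation}

\subsection{Statement of the results}

We place the pycnocline at height $z_0=1-s$, with $s\in(0,1)$. A pycnocline above mid-depth is reduced to this case by the symmetry $(y,b)\mapsto(2-y,-b)$. For $\mu=\delta_{z_0}$ and $\Lambda=2$, equation~\eqref{steady} is solved by the \emph{rest state} $Y=z$ and by the \emph{conjugate flow} $W_\infty(z)$, which is linear in each layer and satisfies $W_\infty(z_0)=1$. In the conjugate flow both layers have depth $1$, and their velocities are $1-s$ and $1+s$.

\begin{Definition}[Bores]\label{D.bore}
A bore of amplitude $s$ is a continuous solution $W$ of~\eqref{steady} with $\mu=\delta_{z_0}$ and $\Lambda=2$ such that
\begin{enumerate}
\item $W$ is smooth in each layer, with bounded derivatives, and $\inf W_z>0$;
\item $W_x>0$ in $S$;
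\item $\nabla(W-z)\to0$ as $x\to-\infty$ and $\nabla(W-W_\infty)\to0$ as $x\to+\infty$, uniformly in $z$.
\end{enumerate}
\end{Definition}

Without the Boussinesq approximation, weak bores were constructed in~\cite{AT}, and continued to large amplitude in~\cite{CWW,CWW2}. We claim no novelty for the next statement, which is proved in Appendix~\ref{S.bores} for completeness.

\begin{Proposition}\label{P.bores}
There exists $s_*>0$ such that a bore exists for every $s\in(0,s_*)$.
\end{Proposition}

From now on we fix any $s\in(0,1)$ and any bore $W$ of amplitude $s$. We measure the thickness of a pycnocline by
\[d(\mu)=\int|z-z_0|\dd\mu(z).\]

\begin{Theorem}[Table-top waves]\label{T.existence}
If $L$ is sufficiently large and $d(\mu)$ is sufficiently small, then~\eqref{steady} has a solution $(Y,\Lambda)$ such that $Y$ is even in $x$, $\inf Y_z>0$, and $\nabla(Y-z)$ decays exponentially as $|x|\to\infty$. One has
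\[|\Lambda-2|+\sup_S|Y(x,z)-W(L-|x|,z)|\to0\qquad\text{as }L\to\infty\text{ and }d(\mu)\to0 .\]
If $\mu=N^2\dd z$ with $N^2\in C^\infty([0,2])$, the corresponding flow $(\bU,\bar b)$ is a smooth solitary wave of~\eqref{Euler} without stagnation points.
\end{Theorem}

\begin{Theorem}[Linear instability]\label{T.linear}
For each sufficiently large $k$ there exists $\lambda_0=(s+i)k+O(1)$ with the following property. Given a neighborhood of $\lambda_0$ and an integer $n_0$, there exist $L_0,d_0>0$ such that, for every smooth stratification with $d(\mu)\leq d_0$ and every $L\geq L_0$, the linearization of~\eqref{Euler} about the wave of Theorem~\ref{T.existence} has at least $n_0$ eigenvalues in this neighborhood. The eigenfunctions belong to $H^m(S)$ for all $m$.
\end{Theorem}

\begin{Theorem}[Nonlinear instability]\label{T.nonlinear}
There exist $L_0,d_0>0$ such that, for every smooth stratification with $d(\mu)\leq d_0$ and every $L\geq L_0$, the wave of Theorem~\ref{T.existence} is orbitally unstable. More precisely, for each $m$ there exists $\vartheta_0>0$ such that, for any $\delta>0$, system~\eqref{Euler} has a classical solution on some interval $[0,T]$ with
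\[\|(\bu,b)(0)-(\bU,\bar b)\|_{H^m}<\delta\qquad\text{and}\qquad\inf_{x_0\in\RR}\|(\bu,b)(T)-(\bU,\bar b)(\cdot+x_0,\cdot)\|_{L^2}\geq\vartheta_0 .\]
\end{Theorem}

\begin{Remark}
No assumption is made on the shape of the pycnocline, so that the usual $\tanh$ profile is covered. Up to a bounded error, $\Re\lambda_0$ is the Kelvin-Helmholtz growth rate of the conjugate flow at wave number $k$. A wide wave thus retains almost all the growth of an infinite shear layer. By Proposition~\ref{P.bores}, there are unstable waves of arbitrarily small amplitude.
\end{Remark}

\section{Technical results}\label{S.technical}

We write $a\lesssim b$ when $a\leq Cb$ with a harmless constant $C$. We use freely that the index of a semi-Fredholm operator is locally constant, and that a holomorphic family of Fredholm operators on a connected domain has a meromorphic inverse if it is invertible at one point.

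\paragraph{Functional setting} All functions of $(x,z)$ on which our operators act vanish on the walls. Let $S_j=(j,j+1)\times(0,2)$ and $|X|_j=\|(X_z,X_{xz},X_{xx})\|_{L^2(S_j)}$. Given a Lipschitz function $\theta(x)$, we define $\cX_\theta$ and $\cU_\theta$ by the norms
\[\|X\|_{\cX_\theta}=\sup_je^{-\theta(j)}|X|_j,\qquad\|f\|_{\cU_\theta}=\sup_je^{-\theta(j)}\|\nabla f\|_{L^2(S_j)} .\]
Estimates such as $X=O(e^{\gamma x})$ refer to these local norms. A test function is \emph{admissible} if $\sum_je^{\theta(j)}|\Phi|_j<\infty$, and $\cY_\theta$ is the dual of the space of admissible functions. The space $\cV_\theta$ is defined likewise from $\|\nabla g\|_{L^2(S_j)}$. Thus $A(\lambda):\cX_\theta\to\cY_\theta$ and $\cL:\cU_\theta\to\cV_\theta$. Functionals converge \emph{locally} if they converge in norm when restricted to test functions supported in any fixed compact set.

In this section $Y$ need not solve~\eqref{steady}. We only assume, for some constant $K$,
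\begin{equation}\label{class}
Y_z\geq K^{-1}\qquad\text{and}\qquad\|\nabla Y(\cdot,z)\|_{H^1(j,j+1)}\leq K\quad\text{for all $j$ and a.e. $z$.}
\end{equation}
We say that \emph{the data converge} if~\eqref{class} holds uniformly, $\nabla Y_n\to\nabla Y$ almost everywhere, $\mu_n\to\mu$ weakly, $\Lambda_n\to\Lambda$ and $\lambda_n\to\lambda$. The corresponding operators are denoted $A_n$ and $\cL_n$.

\begin{Lemma}[Local compactness]\label{L.compact}
Assume that the data converge and $\Re\lambda>0$. Let $\theta_n(0)=0$ and $0<\alpha\leq\theta_n'\leq\beta$. If $X_n$ is bounded in $\cX_{\theta_n}$ and $A_nX_n$ converges locally, then a subsequence of $X_n$ converges in each seminorm $|\cdot|_j$. The analogous statement holds for $\cL_n$ on $\cU_{\theta_n}$, assuming only that $\theta_n'$ is bounded and that the coefficient matrices are bounded, uniformly elliptic and convergent almost everywhere.
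\end{Lemma}

\begin{proof}
Let $X$ be a weak local limit of $X_n$. The coefficients converge boundedly, and $z\mapsto\int X_x\Phi_x\dd x$ is H\"older continuous, uniformly for bounded $\Phi$ with fixed support. Hence $A_nX\to AX=\lim A_nX_n$ locally. Subtracting $X$, we may assume that $X_n\rightharpoonup0$, that $A_nX_n\to0$ locally, and that $|X_n|_j\lesssim e^{\alpha j}+e^{\beta j}$.

By Rellich's theorem, $\partial_xX_n\to0$ in $L^2_{\rm loc}$. Testing against $\chi(x)^4\overline{X_n}$, with $\chi$ a cut-off function, and using $\int|f|^2\dd\mu\leq2\|f\|_{L^2_z}\|f_z\|_{L^2_z}$, we obtain the Caccioppoli inequality
\begin{equation}\label{Caccioppoli}
|X_n|_j\lesssim\|\nabla X_n\|_{L^2(S_{j-1}\cup S_j\cup S_{j+1})}+(\text{local norm of }A_nX_n).
\end{equation}
For $\cL_n$, the corresponding inequality concludes the proof. For $A_n$, it remains to prove that $\partial_zX_n\to0$ in $L^2_{\rm loc}$.

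Fix $g\in C_c^\infty(\RR)$ and, omitting the index on the coefficients, set
\[I_n(z)=\int hq^2\,(D\partial_zX_n)\,D'g\dd x .\]
Test the equation against $g(x)\varphi(z)$, with $\varphi\in H^1_0(0,2)$. The terms containing $\varphi'$ are $\int I_n\varphi'\dd z$ and terms which are linear in $\partial_xX_n$ and $\partial_x^2X_n$. The latter are $o(1)\|\varphi'\|_{L^2}$, by an integration by parts in $x$ and~\eqref{class}. Therefore
\[\Big|\int I_n\varphi'\dd z\Big|\leq C\|\varphi\|_{L^\infty}+o(1)\|\varphi'\|_{L^2}.\]
Choose for $\varphi'$ the function $\overline{I_n}$ minus its mean. Since $I_n\rightharpoonup0$ in $L^2(0,2)$, the mean tends to zero and $\varphi\to0$ uniformly. Hence $I_n\to0$ in $L^2(0,2)$.

For functions of $x$ alone, set $\|V\|_*^2=\int(|V|^2+|V'|^2)(e^{\alpha x/2}+e^{2\beta x})^{-2}\dd x$, and let $(g_i)$ be a dense sequence of test functions. We claim that for all $R,\epsilon>0$ there exists $m$ such that
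\[\|V\|_{L^2(-R,R)}\leq\epsilon\|V\|_*+m\sum_{i\leq m}\Big|\int hq^2\,DV\,D'g_i\dd x\Big|\]
for all large $n$, almost all $z$ and all $V$. Indeed, by~\eqref{class} the coefficients range over a relatively compact subset of $C_{\rm loc}(\RR)$. If the claim failed, we would obtain in the limit $V\neq0$ with $\|V\|_*<\infty$ and $D(q^2DV)=0$. But $\Re\lambda\geq0$, so that a nonzero element of the kernel of $D$ has modulus bounded from below as $x\to-\infty$. Hence $DV=0$, and then $V=0$, a contradiction. We conclude by applying the claim to $V=\partial_zX_n(\cdot,z)$ and taking the $L^2$ norm in $z$.
\end{proof}

\begin{Corollary}\label{C.limit}
Under the same hypotheses on $\lambda$ and the slopes of the weights, the following holds for $A$, and likewise for $\cL$.
\begin{enumerate}
\item Let $\|X_n\|_{\cX_{\theta_n}}=1$ and $\|A_nX_n\|_{\cY_{\theta_n}}\to0$. Choose $j_n$ with $e^{-\theta_n(j_n)}|X_n|_{j_n}\geq1/2$, and assume that the data translated by $j_n$ converge. Then a subsequence of $e^{-\theta_n(j_n)}X_n(\cdot+j_n)$ converges to a nonzero solution of the limit equation in $\cX_\theta$, where $\theta=\lim\big(\theta_n(\cdot+j_n)-\theta_n(j_n)\big)$.
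\item Assume that $\theta'=\gamma_\pm$ near $\pm\infty$, and that the coefficients of $A$ converge as $x\to\pm\infty$ to those of operators which are injective on $\cX_{\gamma_\pm x}$. Then $A$ is semi-Fredholm on $\cX_\theta$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The first item is immediate. For the second, let $X_n$ be bounded with $AX_n$ convergent, and subtract a weak local limit. If the difference did not tend to zero in norm, the points $j_n$ would escape to infinity by Lemma~\ref{L.compact}, and the first item would contradict the injectivity. Hence $A$ has finite-dimensional kernel and closed range.
\end{proof}

\paragraph{Parallel flows} When $Y$ is independent of $x$, one has $A(\lambda)(e^{\nu x}v)=e^{\nu x}\hat A(\lambda,\nu)v$, where $\hat A:H^1_0(0,2)\to H^{-1}(0,2)$ has the symmetric form
\[\hat a(v,\tilde v)=-\int(\lambda+u\nu)^2(uv'\tilde v'-\nu^2hv\tilde v)\dd z+\Lambda\nu^2\int v\tilde v\dd\mu .\]
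We call $\nu$ a \emph{root} if $\hat A(\lambda,\nu)$ is not invertible. The next lemma follows Kondrat'ev's method~\cite{Kon}.

\begin{Lemma}\label{L.parallel}
Let $\gamma'<\gamma$ and $\inf(\Re\lambda+\gamma'u)>0$. Assume that there is no root with real part $\gamma$ or $\gamma'$.
\begin{enumerate}
\item $A(\lambda):\cX_{\gamma x}\to\cY_{\gamma x}$ has a bounded inverse $A_\gamma^{-1}$, and similarly for $\gamma'$.
\item If $F\in\cY_{\gamma x}\cap\cY_{\gamma'x}$ has Laplace transform $\hat F$, then $A_\gamma^{-1}F-A_{\gamma'}^{-1}F$ is the sum of the residues of $e^{\nu x}\hat A(\lambda,\nu)^{-1}\hat F(\nu)$ in $\gamma'<\Re\nu<\gamma$. A simple root with kernel $v$ contributes
\[\frac{F(e^{-\nu x}v)}{\partial_\nu\hat a(v,v)}\,e^{\nu x}v .\]
\item When the data converge, these bounds are uniform, and the roots converge, as do the kernels of simple roots and the numbers $\partial_\nu\hat a(v,v)$.
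\end{enumerate}
The same holds for $\cL$, without restriction on $\gamma'$.
\end{Lemma}

\begin{proof}
For $|\Im\nu|$ large, $-\nu^{-2}\hat a(v,\bar v)$ is uniformly coercive with respect to $\|v'\|^2+|\nu|^2\|v\|^2$. For bounded $\nu$, the homogeneous equation is the system
\[v'=h(\lambda+u\nu)^{-2}\tau,\qquad{\rm d}\tau=-\nu^2v\,\big(h(\lambda+u\nu)^2\dd z+\Lambda\dd\mu\big).\]
Its solutions vanishing at $z=0$ and at $z=2$ solve Volterra equations. They are thus holomorphic in $(\lambda,\nu)$ and depend continuously on the data. They determine the Green function, and the roots are the zeros of their Wronskian. This gives the third item. For $F$ supported in $|x-j|\leq1$, the inverse Laplace transform on lines close to $\Re\nu=\gamma$ gives a solution of size $e^{\gamma(x-j)-\epsilon|x-j|}$. Summing over a partition of unity proves surjectivity, and the same construction for the transposed operator proves injectivity. The second item follows by moving the line of integration.
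\end{proof}

We refer to the following consequence as \emph{shifting}. Suppose that the coefficients of $A$ converge to those of a parallel flow at the rate $e^{-\kappa_0x}$ as $x\to+\infty$, and that $X=O(e^{\gamma x})$ solves $AX=0$ for large $x$. Cutting off $X$ and applying the lemma, we find that $X$ is a sum of residues plus $O(e^{\gamma'x})$, provided $\gamma-\gamma'<\kappa_0$. The operation can be repeated as long as the residues vanish, and it applies similarly at $-\infty$.

\paragraph{The dispersion relations} Let $\mu=\delta_{z_0}$ and $\Lambda=2$, and consider layers of depths $H_\pm$ with constant velocities $u_\pm$. If $\nu(\lambda+u_\pm\nu)\sin(\nu H_\pm)\neq0$, solving the above system shows that the roots are given, with multiplicity, by
\begin{equation}\label{dispersion}
(\lambda+u_-\nu)^2\cot(\nu H_-)+(\lambda+u_+\nu)^2\cot(\nu H_+)=2\nu,
\end{equation}
and that their kernels can be normalized by $v(z_0)=1$. Equation~\eqref{dispersion} reads $(\lambda+\nu)^2=\nu^2c_0(\nu)^2$ for the rest state and $(\lambda+\nu)^2=\nu^2c(\nu)^2$ for the conjugate flow, where
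\[c_0(\nu)^2=\frac{\sin^2\nu-\sin^2(s\nu)}{\nu\sin\nu\cos\nu},\qquad c(\nu)^2=\frac{\tan\nu}\nu-s^2 .\]
In particular, the roots of the conjugate flow in $0<\Re\nu<\pi$ are the zeros of
\[\Delta(\lambda,\nu)=\big((\lambda+\nu)^2+s^2\nu^2\big)\cos\nu-\nu\sin\nu .\]
The function $c$ increases on $[0,\pi/2)$ from $\sqrt{1-s^2}$ to infinity. We define $\kappa\in(0,\pi/2)$, $\alpha\in(0,\kappa)$, $\lambda_*<0$ and $k_c>0$ by
\[c(\kappa)=1,\qquad-\lambda_*=\alpha(1-c(\alpha))=\max_{0\leq\nu\leq\kappa}\nu(1-c(\nu)),\qquad\tanh k_c=s^2k_c .\]
The point $(\lambda_*,\alpha)$ is the branch point mentioned in the introduction. The next lemma is the reason why it can be reached.

\begin{Lemma}[Rest state]\label{L.rest}
The equation $(\lambda+\nu)^2=\nu^2c_0(\nu)^2$ has no solution with $\Re\lambda\geq\lambda_*$ and $\Re\nu=\alpha$, and none with $\Re\lambda>0$ and $0\leq\Re\nu\leq\kappa$. Moreover, $c_0<1$ on $(0,\kappa]$.
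\end{Lemma}

\begin{proof}
For $0<a<\pi/2$ one has $\sin(sa)>s\sin a$, and therefore
\begin{equation}\label{key}
c_0(a)^2<(1-s^2)\frac{\tan a}a<c(a)^2 .
\end{equation}
It is thus sufficient to prove that $|\Re(\nu c_0(\nu))|\leq ac_0(a)$ when $\Re\nu=a\in[0,\pi/2)$. The function $c_0^2/2$ is the Dirichlet Green function of $-\partial_z^2-\nu^2$, evaluated at $(z_0,z_0)$. With $m_n=n\pi/2$, this gives
\[\nu^2c_0(\nu)^2=\sum_{n\geq1}\frac{2\nu^2\sin^2(m_nz_0)}{m_n^2-\nu^2}=\sum_{n\geq1}4m_n\sin^2(m_nz_0)\int_0^\infty\sinh^2(\nu x/2)\,e^{-m_nx}\dd x .\]
The function $\zeta\mapsto(\Re\sqrt\zeta)^2=(|\zeta|+\Re\zeta)/2$ is subadditive and positively homogeneous, and $|\Re\sinh(\nu x/2)|\leq\sinh(ax/2)$. The inequality follows.
\end{proof}

\begin{Lemma}[Conjugate flow]\label{L.plateau}
Let $\Omega=\{0<\Re\nu<|\Im\nu|\}$. Counting multiplicities, $\Delta(\lambda,\cdot)$ has
\begin{enumerate}
\item no zero in $\pi/2<\Re\nu<\pi$, if $\lambda\in[\lambda_*,0]$;
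\item no zero on the rays $\Re\nu=|\Im\nu|>0$, and exactly one zero $\nu_1(\lambda)$ in the triangle $|\Im\nu|<\Re\nu<\pi$, if $\Re\lambda\geq0$; moreover $\nu_1(0)=\kappa$;
\item at most one zero in $\overline\Omega$ if $\Re\lambda>0$, and none in $\Omega$ if $\lambda\in i[0,k_c]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By comparison with $(1+s^2)\nu^2\cos\nu$, there are $2n+2$ zeros in the square $|\Re\nu|,|\Im\nu|<n\pi$ when $n$ is large. For $\lambda\in(\lambda_*,0)$ we can locate all of them. The equation $\lambda=-\nu(1-c(\nu))$ has two solutions in $(0,\kappa)$, and $\lambda=-\nu(1+c(\nu))$ has one in $(0,\pi/2)$. In addition, $\Delta$ changes sign on $(-\pi/2,0)$ and on $\pm(j\pi,j\pi+\pi/2)$ for $1\leq j<n$. This proves the first item, the endpoints following by continuity. It also shows that the zeros are real for $\lambda=0$.

Set $F=\nu\tan\nu-s^2\nu^2$. A zero with $\Re\lambda\geq0$ and $\Re\nu=a>0$ satisfies $|\Re\sqrt F|\geq a$, hence
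\begin{equation}\label{parabola}
(\Im F)^2\geq4a^2(a^2-\Re F).
\end{equation}
Let $\nu=a(1+i)$. The expansion $T=\tan\nu/\nu=\sum_{n\geq0}2/((n+\frac12)^2\pi^2-\nu^2)$ shows that $\Im T>0$ and $0<\Re T<1$. Since $F=2ia^2(T-s^2)$, we have $\Re F<0$ and $|\Im F|<2a^2$, which contradicts~\eqref{parabola}. The other ray is obtained by conjugation. If $\nu=\pi+ik$ with $|k|\leq\pi$, then
\[\Re F=-k\tanh k-s^2(\pi^2-k^2)\leq0,\qquad|\Im F|=\pi|\tanh k-2s^2k|<2\pi^2,\]
which again contradicts~\eqref{parabola}. The vertex $\nu=0$ is a zero only for $\lambda=0$. The number of zeros in the triangle is thus constant for $\lambda\neq0$, and it equals one because $\lambda^{-2}\Delta\to\cos\nu$ as $\lambda\to+\infty$. For $\lambda=0$ the only zero is $\kappa$.

Let now $\Re\lambda>0$. There is an imaginary zero only if $\lambda$ lies on one of the two curves
\[\lambda=ik+\sqrt{s^2k^2-k\tanh k},\qquad\pm k>k_c .\]
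This zero is $\nu=-ik$, and it is simple, since $\lambda+\nu>0$ while $F'(\nu)$ is imaginary. The two curves are graphs over the imaginary axis, and they cut the half-plane into a middle component, which contains the positive real axis, and two outer ones. As $\tan\nu$ is bounded on $\overline\Omega$, zeros cannot escape to infinity in $\overline\Omega$, so that their number is constant on each component. For $\lambda>0$ and $\nu\in\overline\Omega$ one has $|\lambda+(1\pm is)\nu|\gtrsim\lambda+|\nu|$. Taking $\lambda$ large, we see that there is no zero in $\overline\Omega$ for $\lambda$ in the middle component. Only one simple zero can enter when a curve is crossed. Finally, $i[0,k_c]$ lies in the closure of the middle component.
\end{proof}

The second item shows that the Kelvin-Helmholtz root, which lies in $\Omega$, never meets the evanescent roots when $\Re\lambda\geq0$. In this sense the conjugate flow is only convectively unstable.

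\section{The steady problem}

\subsection{Properties of bores}

\begin{Lemma}\label{L.Agmon}
Set $\rho(x,z)=\int_0^zh^3\dd z'$, and assume that, for some $\epsilon>0$ and all $x$ in an interval $I$,
\begin{equation}\label{supercritical}
\Lambda\int\frac{\rho(x,z)\,(\rho(x,2)-\rho(x,z))}{\rho(x,2)}\dd\mu(z)\leq1-\epsilon .
\end{equation}
If $f\in\cU_0$ solves $\cL f=0$ for $x\in I$, then $\|\nabla f\|_{L^2(S_j)}\lesssim e^{-\kappa_0\dist(j,\partial I)}\|f\|_{\cU_0}$ for $j\in I$, with $\kappa_0>0$ depending only on $\epsilon$ and $K$. In particular, $f=0$ if $I=\RR$.
\end{Lemma}

\begin{proof}
By the Cauchy-Schwarz inequality on $(0,z)$ and on $(z,2)$, $f(x,z)^2$ is at most the integrand in~\eqref{supercritical} times $\int u^3f_z^2\dd z$. Hence $Q$ is coercive on functions supported over $I$. The estimate follows by testing against $\chi^2e^{2\phi}f$, with $\chi$ a cut-off function and $|\phi'|\leq\kappa_0$ small.
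\end{proof}

In the two-layer case, the left-hand side of~\eqref{supercritical} equals $1-s^2$ for the rest state and $(1+s^2)^{-1}$ for the conjugate flow. Thus~\eqref{supercritical} holds whenever $d(\mu)$ and $\Lambda-2$ are small and $h(x,\cdot)$ is close in $L^1$ to its value in one of these flows.

\begin{Lemma}\label{L.bore}
Let $\cL$ be the operator associated with the bore.
\begin{enumerate}
\item $W_x$ decays exponentially with its derivatives in each layer, and spans the kernel of $\cL$ in $\cU_0$.
\item For any $\beta'\in(\kappa,\pi)$ one has, as $x\to+\infty$ and with all derivatives in each layer,
\begin{equation}\label{expansion}
W=W_\infty+\sum_{0<n\kappa\leq\beta'}W_n(z)e^{-n\kappa x}+O(e^{-\beta'x}),\qquad W_1\neq0 .
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{L.Agmon}, every element $f$ of the kernel decays exponentially. This applies to $W_x$, and its derivatives decay by interpolation. Testing $\cL W_x=0$ against $g^2/W_x$ gives
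\[Q(g,g)=\iint uW_x^2\,|\nabla_*(g/W_x)|^2\dd x\dd z\]
for real $g$ with compact support in $S$. By Fatou's lemma, the inequality $\geq$ holds for all $g\in H^1_0(S)$. Since $Q(f,f)=0$, the ratio $f/W_x$ is constant.

Let $\cL_\infty$ be the operator of the conjugate flow. The squares of its roots are the eigenvalues of a coercive Sturm-Liouville problem. The roots are therefore real and simple, and only the two smallest have a kernel of one sign. By~\eqref{dispersion} with $\lambda=0$, these are $\pm\kappa$, and the others have modulus at least $\pi$. Now $f=W-W_\infty$ decays exponentially and solves $\cL_\infty f=\Div\mathcal N(\nabla f)$, where $\mathcal N$ is analytic and at least quadratic in each layer. We apply Lemma~\ref{L.parallel} repeatedly to $f$ and its $x$-derivatives, and recover the $z$-derivatives from the equation. The root $-\kappa$ produces the term $W_1$. For $n\geq2$ the source term proportional to $e^{-n\kappa x}$ determines $W_n$, since $-n\kappa$ is not a root. This gives the expansion.

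Suppose that $W_1=0$, and apply shifting to $\cL W_x=0$. If some residue is nonzero, the first one has a kernel which changes sign, and this contradicts $W_x>0$. Otherwise $W_x$ decays faster than any exponential, which contradicts Harnack's inequality along the line $z=z_0/2$.
\end{proof}

\subsection{Gluing two bores; proof of Theorem~\ref{T.existence}}

Limits are taken here as $L\to\infty$ and $d(\mu)\to0$. We use the norms
\[\|g\|_{(2)}=\sup_j\|(g,g_x,g_{xx})\|_{L^2(S_j)},\qquad\|g\|_\cB=\|g\|_{(2)}+\operatorname*{ess\,sup}_z\,\sup_j\|g(\cdot,z)\|_{H^1(j,j+1)} .\]
If $g\in\cB$, then $g_x$ belongs locally to both $L^\infty_zL^2_x$ and $L^2_zL^\infty_x$. Hence $\cB\subset L^\infty$ is a Banach algebra, stable under composition with smooth functions. We write~\eqref{steady} as $\Div\mathbf F=0$, where
\[\mathbf F(Y,\Lambda,\mu)=\Big(w,\ -\sigma+\Lambda\int_{[0,z]}(Y-z')\dd\mu(z')\Big),\qquad\sigma=\frac{q^2}2=\frac{1+Y_x^2}{2Y_z^2} .\]
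A distribution is measured by the infimum of $\|G_1\|_{(2)}+\|G_2\|_\cB$ over its representations as $\Div G$.

\paragraph{An approximate solution} Let $W^L(x,z)=W(L-\varrho(x),z)$, where $\varrho$ is smooth, even, and equal to $|x|$ for $|x|\geq1$. On $|x|\leq2$, $W^L$ converges smoothly in each layer to $W_\infty$, so that $\Div\mathbf F(W^L,2,\delta_{z_0})\to0$. Let $\sigma^L$ be the corresponding value of $\sigma$, and set $\zeta=W^L(\cdot,z_0)-z_0$, $M(z)=\mu([0,z])$ and $H=\mathbf 1_{z\geq z_0}$. We define $h^0>0$ and $Y^0$ by
\[\frac{1+(W^L_x)^2}{2(h^0)^2}=\sigma^L+2\zeta(M-H),\qquad Y^0=W^L+\Big(\int_0^z-\frac z2\int_0^2\Big)(h^0-W^L_z)\dd z' .\]
The function $\sigma^L$ is Lipschitz in each layer and has the jump $2\zeta+o(1)$ at $z_0$, while $M-H\to0$ uniformly away from $z_0$. Hence $\sigma^L+2\zeta(M-H)$ is bounded from below by a positive constant. Since $\|M-H\|_{L^1}=d(\mu)$, we have, with all $x$-derivatives,
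\[h^0-W^L_z=O(|M-H|),\qquad Y^0-W^L=O(d(\mu)),\qquad Y^0_z-h^0=O(d(\mu)).\]
The first component of $\mathbf F(Y^0,2,\mu)-\mathbf F(W^L,2,\delta_{z_0})$ thus tends to zero for the norm $\|\cdot\|_{(2)}$. The second one equals $2\int_{[0,z]}(Y^0-z'-\zeta)\dd\mu+O(d(\mu))$, and tends to zero in $\cB$. Hence $\Div\mathbf F(Y^0,2,\mu)\to0$.

\paragraph{The linearized problem} Let $\cL$ be associated with $(Y^0,2,\mu)$, and set
\begin{equation}\label{ell}
\ell(f)=\int_0^1f(x,z_0)\dd x,\qquad\ell_L(f)=\int_{-L}^{-L+1}f(x,z_0)\dd x .
\end{equation}
We claim that, on even functions, the map
\[\cU_0\times\RR\ni(f,\tau)\mapsto\big(\cL f-\tau(Y^0-z)\mu,\ \ell_L(f)\big)\in\cV_0\times\RR\]
has a uniformly bounded inverse. Suppose that a sequence of unit vectors has images tending to zero. Translating by $-L$, we find in the limit a solution of $\cL f=\tau(W-z)\delta_{z_0}$ for the bore, with $f\in\cU_0$ and $\ell(f)=0$. Testing against $W_x$ gives $\tau s^2/2=0$. Hence $\tau\to0$, and Corollary~\ref{C.limit} provides a nonzero bounded solution of a limit equation. By evenness, the limit flow is either the bore, with $\ell(f)=0$, or the rest state, or the conjugate flow. Lemmata~\ref{L.Agmon} and~\ref{L.bore} exclude the three cases, so that the map is uniformly bounded from below. Its index is zero, because $\cL$ remains semi-Fredholm along the homotopy $z+t(Y^0-z)$ and is invertible for $t=0$. The claim is proved.

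The $x$-derivatives of the coefficients of $\cL$ are uniformly bounded. If $\cL f=\Div G$, difference quotients in $x$ and the Caccioppoli inequality give $\|\nabla f\|_{(2)}\lesssim\|f\|_{\cU_0}+\|G\|_{(2)}$, which controls $f_x$ in $\cB$. By the equation, the flux $uq^2f_z-uwf_x+G_2$ then has bounded variation in $z$ with values in $H^1(j,j+1)$. This controls $f_z$ in $\cB$. The inverse is therefore uniformly bounded for the norm $\|\nabla f\|_\cB$ on the solution and the above norm on distributions.

The map $(\nabla Y,\Lambda)\mapsto\mathbf F$ has uniformly bounded second derivatives in $\cB$ near $(\nabla Y^0,2)$. The contraction principle yields an even solution $(Y,\Lambda)$, unique near $(Y^0,2)$ under the condition $\ell_L(Y-Y^0)=0$, with
\[\|\nabla(Y-Y^0)\|_\cB+|\Lambda-2|\to0 .\]
In particular, \eqref{class} holds uniformly. Any sequence of translates of these data has a subsequence converging to the rest state, the conjugate flow, or a translate of $W$ or $\check W$.

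\paragraph{Decay and regularity} We show that there is a uniform $\kappa_0>0$ such that
\begin{equation}\label{decay}
\begin{aligned}
|\nabla Y(x,z)-(0,Y_z(0,z))|&\lesssim e^{-\kappa_0(L-|x|)}&&\text{for }|x|\leq L,\\
|\nabla Y(x,z)-(0,1)|&\lesssim e^{-\kappa_0(|x|-L)}&&\text{for }|x|\geq L .
\end{aligned}
\end{equation}
Let us call a quantity small if it is exponentially small in $\big||x|-L\big|$. Lemma~\ref{L.Agmon} applies to $Y_x$ outside a fixed neighborhood of $x=\pm L$, so that $\nabla Y_x$ is small in $L^2(S_j)$. By interpolation with the bound in $\cB$, $Y_x$ is small in $L^\infty$ and $w_x$ is small in $L^2_zL^\infty_x$. For $|x-x'|\leq1$, the function $\sigma(x,\cdot)-\sigma(x',\cdot)$ is small in $L^2$ and has small total variation by~\eqref{steady}. It is thus uniformly small, and so is $Y_z(x,\cdot)-Y_z(x',\cdot)$. Summing over unit steps gives~\eqref{decay}, once we know that the limit $z+\eta(z)$ of $Y$ at infinity is the rest state. This limit solves~\eqref{steady}, and testing against $\eta$ gives $(1+o(1))\int\eta_z^2\dd z=\Lambda\int\eta^2\dd\mu$. By the proof of Lemma~\ref{L.Agmon}, this forces $\eta=0$.

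If $N^2$ is smooth, then~\eqref{steady} gives $Y\in H^2_{\rm loc}$. The inverse function $z(x,y)$ is then a strong solution of the semilinear equation~\eqref{DJL}. By elliptic regularity, $z-y$ is smooth and decays exponentially with all its derivatives. Theorem~\ref{T.existence} is proved.

\section{The bore problem}\label{S.bore}

In this section $Y=W$, $\mu=\delta_{z_0}$ and $\Lambda=2$. We use the weight $\theta(x)=\alpha x$ for $x\leq0$ and $\theta(x)=\beta x$ for $x\geq0$, where $\beta\in(\pi/2,\pi)$ is chosen below. Our aim is to show that the bore couples the evanescent mode to the Kelvin-Helmholtz mode.

\begin{Proposition}\label{P.coupling}
For every sufficiently large $k$, there exist $\lambda_0=(s+i)k+O(1)$ and $\beta$ such that the following holds.
\begin{enumerate}
\item For $\lambda=\lambda_0$, the conjugate flow has exactly two roots $\nu_1,\nu_2$ in $0<\Re\nu<\pi$. They are simple, have the same real part $\beta_0<\beta$, and satisfy $\partial_\lambda(\nu_1-\nu_2)\neq0$.
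\item The map $(A(\lambda_0),\ell):\cX_\theta\to\cY_\theta\times\CC$ is an isomorphism.
\item Let $v_1,v_2$ be the kernels associated with these roots. The solution of $A(\lambda_0)Z=0$, $\ell(Z)=1$ satisfies, for some $\epsilon>0$ and as $x\to+\infty$,
\[Z=r_1e^{\nu_1x}v_1+r_2e^{\nu_2x}v_2+O(e^{(\beta_0-\epsilon)x})\qquad\text{with }r_1r_2\neq0 .\]
\end{enumerate}
\end{Proposition}

\subsection{The irrotational formulation}

We shall need negative values of $\lambda$, for which the transport operator $D$ may not be invertible. In a two-layer fluid this difficulty can be removed. Below, $a^{(2)}$ is understood as the sum of the integrals over the two layers.

\begin{Lemma}\label{L.irrotational}
With $\mathfrak t=2+(uw_x)|_{z_0^-}-(uw_x)|_{z_0^+}$, one has
\[a_\lambda(X,\Phi)=a^{(2)}(DX,D'\Phi)-\int\mathfrak t\,(X_x\Phi_x)(x,z_0)\dd x .\]
\end{Lemma}

\begin{proof}
We compare powers of $\lambda$, noting that $a^{(2)}$ is the Dirichlet form in Eulerian variables. The terms in $\lambda^2$ agree. In each layer $u$ is harmonic, so that $\iint\nabla(uf)\cdot\nabla(ug)\dd x\dd y$ equals $\iint u^2\nabla f\cdot\nabla g\dd x\dd y$ plus the boundary integral of $u\,\partial_nu\,fg$. By the Cauchy-Riemann equations, the latter is $\int uw_xfg\dd x$ for the lower layer, and has the opposite sign for the upper one. This identifies the constant terms. Since $\nabla\bU$ is symmetric in each layer and $uX_x=\bU\cdot\nabla_*X$,
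\[a^{(2)}(X,u\Phi_x)-a^{(2)}(uX_x,\Phi)=\iint\nabla_*X\cdot\partial_x\nabla_*\Phi-\nabla_*\Phi\cdot\partial_x\nabla_*X\dd x\dd z ,\]
which is $a^{(1)}(X,\Phi)$ after an integration by parts in $x$.
\end{proof}

Fix a smooth function $\chi_0(z)$ which vanishes on the walls and equals $1$ at $z_0$. We set $E_\lambda X=uX_x+\lambda\chi_0(z)X(x,z_0)$, and let $P(\lambda):\cX_\theta\to\cY_\theta$ be the operator with form
\[p_\lambda(X,\Phi)=a^{(2)}(E_\lambda X,E_{-\lambda}\Phi)-\int\mathfrak t\,(X_x\Phi_x)(x,z_0)\dd x .\]
We have $DX=E_\lambda J_\lambda X$, where
\[J_\lambda X=X+\lambda\int_{-\infty}^xh\,\big(X-\chi_0X(\cdot,z_0)\big)\dd x' .\]
The operator $J_\lambda$ preserves the trace on $z=z_0$. If $\Re\lambda\geq0$ or $|\lambda|$ is small, it is an isomorphism of $\cX_\theta$. Its inverse is $D^{-1}E_\lambda$, where $D$ is inverted by integrating from $-\infty$. The same holds for admissible test functions, with $-\lambda$ in place of $\lambda$ and integrals taken from $+\infty$. By Lemma~\ref{L.irrotational}, $(A(\lambda),\ell)$ and $(P(\lambda),\ell)$ are equivalent for these values of $\lambda$.

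The advantage of $P(\lambda)$ is that Corollary~\ref{C.limit} and the first two items of Lemma~\ref{L.parallel} hold for it for \emph{every} $\lambda\in\CC$, for weights with positive slopes. Indeed, $\partial_x:\cX_\theta\to\cU_\theta$ is then an isomorphism, and likewise for test functions. In terms of $f=X_x$ and $g=\Phi_x$, the form $p_\lambda$ is $Q(f,g)$ plus terms in which $f$ or $g$ enters only through the primitive of its trace on $z=z_0$, measured in $H^1_{\rm loc}(\RR)$. By compactness of the trace, these terms tend to zero locally along bounded sequences $f_n\rightharpoonup0$. Lemma~\ref{L.compact} thus follows from its version for $\cL$.

At either end of the bore, the symbol $\hat P(\lambda,\nu)$ differs from $-\nu^2\hat\cL(\nu)$ by an operator of finite rank, whose relative size is $O(|\nu|^{-1/2})$ as $|\Im\nu|\to\infty$. It is a holomorphic Fredholm family on $\{\nu\neq0\}\subset\CC^2$, so that its inverse is meromorphic there. When $\nu\sin(\nu H_\pm)\neq0$, its roots are again given by~\eqref{dispersion}.

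\subsection{Analytic continuation; proof of Proposition~\ref{P.coupling}}

We join the evanescent root to the Kelvin-Helmholtz root by a path in the complex curve $\{\Delta=0\}\subset\CC^2$, made of four arcs.
\begin{enumerate}
\item $\nu$ decreases from $\kappa$ to $0$, and $\lambda=-\nu(1-c(\nu))\in[\lambda_*,0]$.
\item $\nu=-it$ with $0\leq t\leq k_c$, and $\lambda=-\nu(1-c(\nu))\in i[0,k_c]$.
\item $\nu=-it$ with $k_c\leq t\leq k$, and $\lambda=it+\sqrt{s^2t^2-t\tanh t}$.
\item $\nu=a-ik$ with $a$ increasing from $0$, and $\lambda=-\nu+\sqrt{\nu\tan\nu-s^2\nu^2}$.
\end{enumerate}
On the last arc, $\lambda=(s+i)k+O(1)$ as long as $a\leq\pi$. We stop at the first $a$ such that $a=\Re\nu_1(\lambda)$, which exists because $0<\Re\nu_1<\pi$. We call the endpoint $(\lambda_0,\nu_2(\lambda_0))$. By Lemma~\ref{L.plateau}, the root $\nu_2$ is simple along this arc, hence holomorphic in $\lambda$. The function $\nu_1-\nu_2$ is not constant, since its real part vanishes only at the end of the arc.

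The first two arcs lie on one smooth branch of the curve through the origin, and we make a small detour on this branch to avoid $\nu=0$. At all other points of the path the curve is smooth: $\partial_\lambda\Delta\neq0$ except at $t=k_c$, where $\partial_\nu\Delta\neq0$.

By Lemma~\ref{L.plateau}, for $\lambda$ on the path, a zero of $\Delta(\lambda,\cdot)$ in $0<\Re\nu<\pi$ has real part at most $\pi/2$ on the first arc, and at most $\Re\nu_1(\lambda)$ on the other three. We choose $\beta<\pi$ larger than all these numbers, and then $\beta'\in(\beta,\pi)$ with $\beta'-\beta<\kappa$. Moreover, $\Re\lambda\geq\lambda_*$ on the path. By Lemma~\ref{L.rest}, its projection on the $\lambda$-plane has a connected open neighborhood $\cD$ on which the rest state has no root with $\Re\nu=\alpha$, and the conjugate flow has none with $\Re\nu=\beta$. Thus $P(\lambda)$ is semi-Fredholm on $\cX_\theta$ for $\lambda\in\cD$.

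\begin{Lemma}\label{L.zero}
The map $(P(0),\ell):\cX_\theta\to\cY_\theta\times\CC$ is an isomorphism, and the kernel of $P(0)$ is spanned by $W-z$.
\end{Lemma}

\begin{proof}
Since $\ell(W-z)>0$, it is sufficient to show that $\cL:\cU_\theta\to\cV_\theta$ has index one and that its kernel is spanned by $W_x$. The operator $\cL_\infty$ is onto, by Lemma~\ref{L.parallel} applied separately to the parts of the source supported near $\pm\infty$, and its kernel is spanned by $e^{\kappa x}W_1$. On the line $\Re\nu=\alpha$, the symbols $\hat\cL$ of the rest state and of the conjugate flow have coercive real parts, because their first positive roots exceed $\alpha$. Hence $(1-t)\cL+t\cL_\infty$ is semi-Fredholm for $0\leq t\leq1$, and $\cL$ has index one.

If $\cL f=0$, shifting gives $f=re^{\kappa x}W_1+O(e^{\gamma x})$ with $\gamma<\kappa$. Let $\chi=1$ for $x\leq R$ and $\chi=0$ for $x\geq R+1$. The quantity $Q(f,\chi W_x)-Q(\chi f,W_x)$ vanishes, and by~\eqref{expansion} it converges to a nonzero multiple of $r\int uW_1^2\dd z$ as $R\to\infty$. Hence $r=0$. Further shifting shows that $f$ is bounded, and we conclude by Lemma~\ref{L.bore}.
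\end{proof}

It follows that $(P(\lambda),\ell)$ has a meromorphic inverse on $\cD$. Let $Z(\lambda)$ be the solution of $P(\lambda)Z=0$, $\ell(Z)=1$. With $\psi=0$ for $x\leq0$ and $\psi=1$ for $x\geq1$, we set
\[\hat Z(\lambda,\nu)=\int e^{-\nu x}\psi(x)Z(\lambda)(x,\cdot)\dd x\in H^1_0(0,2),\qquad\Re\nu>\beta .\]
We insert~\eqref{expansion} in the coefficients of $P$ and take the Laplace transform of the equation satisfied by $\psi Z$. This gives
\begin{equation}\label{recursion}
\hat P(\lambda,\nu)\hat Z(\lambda,\nu)=G(\lambda,\nu)-\sum_{0<n\kappa\leq\beta'}\hat P_n(\lambda,\nu)\hat Z(\lambda,\nu+n\kappa).
\end{equation}
Here $\hat P$ is the symbol of the conjugate flow, the $\hat P_n$ are polynomials in $(\lambda,\nu)$, and $G$ is holomorphic for $\Re\nu>\beta-\beta'$ away from the poles of $Z$. Using~\eqref{recursion} finitely many times, we continue
\[g(\lambda,\nu)=\hat Z(\lambda,\nu)(z_0)\]
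to a meromorphic function of two variables on $\cD\times\{\Re\nu>\beta-\beta',\ \nu\neq0\}$. This domain contains the path. The set $\Pi$ of points at which $g$ is not holomorphic is an analytic subset of it.

Let $\lambda$ be close to $0$ (with $j=1$) or to $\lambda_0$ (with $j=1,2$), and not a pole of $Z$. Then the $\nu_j(\lambda)$ are the first roots encountered when shifting down from $\beta$. Hence $Z(\lambda)(x,z_0)$ is $\sum_jr_j(\lambda)e^{\nu_jx}$ plus a term of strictly lower exponential order, with $r_j$ meromorphic. Near $(\lambda,\nu_j(\lambda))$, the function $g-r_j/(\nu-\nu_j)$ is holomorphic.

\begin{Lemma}\label{L.Evans}
The function $r_1$ does not vanish identically near $\lambda=0$.
\end{Lemma}

\begin{proof}
Otherwise $X(\lambda)=\ell(W-z)J_\lambda^{-1}Z(\lambda)$ is, for small $\lambda$, a holomorphic family of solutions of $A(\lambda)X=0$ which are $O(e^{\gamma x})$ at $+\infty$, with $0<\gamma<\kappa$. Moreover $X(0)=W-z$. The function $\Phi=W-W_\infty$ is admissible for this weight. We differentiate $a_\lambda(X(\lambda),\Phi)=0$ at $\lambda=0$. Since $\cL\Phi_x=0$, we obtain $a^{(1)}(W-z,\Phi)=0$. On the other hand, integrating by parts in $x$ and using $(hq^2)_x=2wW_{xx}-q^2h_x$ and then~\eqref{steady}, we find
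\[a^{(1)}(W-z,\Phi)=\iint2w\Phi_{xx}-q^2\Phi_{xz}\dd x\dd z=4\int\big((W-z)W_x\big)(x,z_0)\dd x=2s^2 .\]
This is a contradiction.
\end{proof}

By Lemma~\ref{L.Evans}, $\Pi$ contains a neighborhood of $(0,\kappa)$ in the curve $\{\Delta=0\}$. An analytic set which contains an open piece of a connected smooth complex curve contains the whole of it. Following the path, we deduce that $\Pi$ contains the graph of $\nu_2$ near $\lambda_0$. Following instead the graph of $\nu_1$ over the last three arcs, we deduce that $\Pi$ contains the graph of $\nu_1$ near $\lambda_0$. Therefore neither $r_1$ nor $r_2$ vanishes identically near $\lambda_0$.

The harmonic function $\Re(\nu_1-\nu_2)$ has no isolated zero. We may thus move $\lambda_0$ slightly in its zero set, so as to avoid the poles of $(P,\ell)^{-1}$ and the zeros of $r_1r_2\,\partial_\lambda(\nu_1-\nu_2)$. Since $J_{\lambda_0}$ preserves the trace on $z=z_0$, the function $J_{\lambda_0}^{-1}Z(\lambda_0)$ has the same coefficients $r_1,r_2$. Proposition~\ref{P.coupling} is proved.

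\section{The solitary wave problem}

We fix $\lambda_0$ as in Proposition~\ref{P.coupling}. Arguing by contradiction, it is sufficient to consider a sequence of table-top waves with smooth stratifications, $L\to\infty$ and $d(\mu)\to0$, and to find $n_0$ eigenvalues converging to $\lambda_0$ along a subsequence. We omit the index of the sequence, and $\lambda$ denotes any sequence converging to $\lambda_0$.

\subsection{Reduction to a scalar equation}

Fix $\epsilon>0$ with $2\epsilon<\kappa_0$, $\epsilon<\beta_0$ and $\beta_0+3\epsilon<\beta$. Let $\theta_L$ vanish at $-L$, and have slope $\beta_0+\epsilon$ on $(-L,L)$ and slope $\alpha$ elsewhere. We introduce the source $G(\Phi)=\ell_L(\check\Phi)$, which is supported at the rear of the wave.

\begin{Lemma}\label{L.Grushin}
Far enough in the sequence, the map
\[\cX_{\theta_L}\times\CC\ni(X,\fm)\mapsto\big(A(\lambda)X-\fm G,\ \ell_L(X)\big)\in\cY_{\theta_L}\times\CC\]
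has a uniformly bounded inverse, for the norm $\|X\|_{\cX_{\theta_L}}+e^{-\theta_L(L)}|\fm|$.
\end{Lemma}

\begin{proof}
Consider first the limit problem at the rear, namely $a^{\check W}_{\lambda_0}(X,\Phi)=\fm\,\ell(\check\Phi)$ for all $\Phi$, with $X=O(e^{(\beta_0+\epsilon)x})$ at $-\infty$ and $X=O(e^{\alpha x})$ at $+\infty$. Shifting improves these two rates to $\beta'$ and $\alpha/2$. Hence $\check X$ is admissible for the weight $\theta$ of Section~\ref{S.bore}, and~\eqref{reflection} gives $a^W_{\lambda_0}(V,\check X)=\fm\,\ell(V)$ for all $V\in\cX_\theta$. Taking $V=Z$ gives $\fm=0$. Then $X=0$, because the operator of the bore is onto.

Suppose now that a sequence of unit vectors has images tending to zero. Translating to the rear, we find $e^{-\theta_L(L)}\fm\to0$. Corollary~\ref{C.limit} then provides a nonzero solution of a limit equation. This is impossible at the rear, as we have just seen. It is impossible at the front, where $\ell(X)=0$, by Proposition~\ref{P.coupling}. It is impossible for the rest state and the conjugate flow, which have no roots with real parts $\alpha$ and $\beta_0+\epsilon$ respectively. The map is thus uniformly bounded from below.

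For a fixed wave, $\theta_L-\alpha x$ is bounded. The operator $A(\lambda)$ remains semi-Fredholm along the homotopy $z+t(Y-z)$, and is invertible for $t=0$ by Lemmata~\ref{L.parallel} and~\ref{L.rest}. The index is therefore zero.
\end{proof}

We define $X$ and the holomorphic function $\fm(\lambda)$ by
\[A(\lambda)X=\fm(\lambda)G,\qquad\ell_L(X)=1 .\]
By Lemmata~\ref{L.parallel} and~\ref{L.rest}, the flow at infinity has no root in a neighborhood of the strip $0\leq\Re\nu\leq\alpha$. Shifting shows that $X$ decays exponentially at both ends.

Let $A^0$ be the operator of the parallel flow with $h=Y_z(0,z)$. We denote by $\tilde\nu_j(\lambda)$ and $\tilde v_j$, $j=1,2$, its roots and kernels converging to $\nu_j$ and $v_j$. We also set $e_j=\partial_\nu\hat a(v_j,v_j)$ for the conjugate flow at $(\lambda_0,\nu_j)$. These numbers are nonzero since the roots are simple.

\begin{Lemma}\label{L.asymptotics}
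If $L\Re(\tilde\nu_1-\tilde\nu_2)$ remains bounded, then
\[-e^{-2\tilde\nu_2L}\,\fm(\lambda)=e_1r_1^2\,e^{2(\tilde\nu_1-\tilde\nu_2)L}+e_2r_2^2+o(1).\]
\end{Lemma}

\begin{proof}
We first describe $X$ in the middle of the plateau, using the coordinate $\xi=x+L$. Let $\chi$ be supported in $0\leq\xi\leq2L-1$ and equal to $1$ on $1\leq\xi\leq2L-2$. By~\eqref{decay} and Lemma~\ref{L.Grushin}, the functional $F=A^0(\chi X)$ is supported in $[0,2L]$, and its local norm is at most a constant times
\[e^{(\beta_0+\epsilon)\xi}\big(e^{-\kappa_0\xi}+e^{-\kappa_0(2L-\xi)}\big).\]
We split $F=F'+F''$ by a cut-off at $\xi=L$, with $F'$ on the left, and invert $A^0$ for the weight $(\beta_0+3\epsilon)\xi$. For this weight $F''$ has norm $O(e^{-4\epsilon L})$, so that it contributes $O(e^{(\beta_0-\epsilon)L})$ near $\xi=L$. The part $F'$ is bounded for the weight $(\beta_0-\epsilon)\xi$, and we apply the second item of Lemma~\ref{L.parallel}. We obtain
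\begin{equation}\label{middle}
X=\sum_{j=1,2}\tilde r_j\,e^{\tilde\nu_j(x+L)}\tilde v_j+O(e^{(\beta_0-\epsilon)L})\qquad\text{for }|x|\leq2 .
\end{equation}
In the coordinate $\xi$, $X$ converges locally to $Z$, by the uniqueness in Proposition~\ref{P.coupling}. The formula for the residues and dominated convergence give $\tilde r_j\to r_j$.

Next we express $\fm$ as a flux through $x=0$. Let $\psi=0$ for $x\leq-1$ and $\psi=1$ for $x\geq1$. The equation gives $a_\lambda(X,\psi\check X)=\fm\,\ell_L(X)=\fm$. Since the wave is even, \eqref{reflection} gives $a_\lambda(\psi X,\check X)=\fm\,\ell_L(\psi X)=0$. Hence
\[\fm=\mathcal W(X,\check X),\qquad\text{where}\quad\mathcal W(X,\Phi)=a_\lambda(X,\psi\Phi)-a_\lambda(\psi X,\Phi).\]
The integrand of $\mathcal W$ is supported in $|x|\leq1$, where the coefficients differ from those of $A^0$ by $O(e^{-\kappa_0L})$. Consider the flux of $A^0$, evaluated on $e^{\tilde\nu_jx}\tilde v_j$ and $e^{-\tilde\nu_lx}\tilde v_l$. These functions solve the equation and its transpose, so that the flux does not change when $\psi$ is translated. It therefore vanishes for $j\neq l$. For $j=l$ it equals $-\big(A^0(\psi e^{\tilde\nu_jx}\tilde v_j)\big)(e^{-\tilde\nu_jx}\tilde v_j)$. This is $-\partial_\nu\hat a(\tilde v_j,\tilde v_j)=-e_j+o(1)$, because the Laplace transform of $\psi e^{\tilde\nu_jx}$ has residue one at $\tilde\nu_j$. We conclude by inserting~\eqref{middle} and using $\Re\tilde\nu_j\to\beta_0$.
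\end{proof}

\subsection{Unstable eigenvalues; proof of Theorem~\ref{T.linear}}

The functions $\tilde\nu_1-\tilde\nu_2$ converge uniformly near $\lambda_0$ to $\nu_1-\nu_2$. By Hurwitz's theorem, there exists $\tilde\lambda_0\to\lambda_0$ at which they take the imaginary value $(\nu_1-\nu_2)(\lambda_0)$. After extraction, $e^{2(\nu_1-\nu_2)(\lambda_0)L}\to e^{i\phi}$. We set $\lambda=\tilde\lambda_0+\tau/L$. By Lemma~\ref{L.asymptotics},
\[-e^{-2\tilde\nu_2L}\,\fm(\lambda)\to e_1r_1^2\,e^{i\phi}\exp\big(2\tau\,\partial_\lambda(\nu_1-\nu_2)(\lambda_0)\big)+e_2r_2^2,\]
uniformly for $\tau$ in compact sets. By Proposition~\ref{P.coupling}, the limit has infinitely many zeros. Hence $\fm$ eventually has $n_0$ distinct zeros converging to $\lambda_0$. For each of them, $X$ is a nonzero, exponentially decaying solution of $A(\lambda)X=0$.

It remains to check its regularity, for a fixed smooth wave. Difference quotients and~\eqref{Caccioppoli} show that all $x$-derivatives of $X$ and $X_z$ are in $L^2(S)$. The equation expresses $\partial_z\big(hD(q^2DX_z)\big)$ in terms of these derivatives. Since $\Re\lambda>0$, the operator $D$ has a bounded inverse on each $H^m(\RR)$, which depends smoothly on $z$. Hence all $x$-derivatives of $X_{zz}$ are in $L^2$, and by induction $X\in H^m(S)$ for all $m$. Finally $DX\neq0$, so that~\eqref{back-to-Euler} defines an eigenfunction. Theorem~\ref{T.linear} is proved.

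\section{Nonlinear instability}

We follow the bootstrap strategy used for ideal fluids in~\cite{FSV,BGS}; see also~\cite{LWZ} for unstable manifolds of stratified flows. We fix a smooth wave of Theorem~\ref{T.existence} having an eigenvalue $\lambda$ with $\Re\lambda>0$. A perturbation $V=(v,b)$, with vorticity $\omega=\partial_yv_1-\partial_xv_2$, satisfies
\begin{align*}
(\partial_t+(\bU+v)\cdot\nabla)v+v\cdot\nabla\bU+\nabla p&=b\,\be_y,\\
(\partial_t+(\bU+v)\cdot\nabla)b+v\cdot\nabla\bar b&=0,\\
(\partial_t+(\bU+v)\cdot\nabla)\omega+v\cdot\nabla\Delta z&=-\partial_xb .
\end{align*}
The horizontal component of $\bU$ is bounded from below by a positive constant. The functions $\bU-\be_x$ and $\nabla\bar b-\Lambda N^2(y)\be_y$ are $O(e^{-\kappa_0|x|})$ with all their derivatives. By the classical energy method, the problem is locally well-posed in $H^m$ for $m\geq3$, and solutions continue as long as this norm is bounded. The linearized equations generate a group $e^{t\mathcal A}$ on $L^2$.

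\subsection{A high-order estimate}

The next lemma expresses that high frequencies leave the wave before they can grow.

\begin{Lemma}\label{L.energy}
For any $m\geq3$ and $\gamma>0$, there is a quadratic functional $\cE$, equivalent to $\|V\|_{H^m}^2$, such that
\[\frac{{\rm d}\cE}{{\rm d}t}\leq\gamma\,\cE+C\|V\|_{L^2}^2+C\cE^{3/2}.\]
\end{Lemma}

\begin{proof}
We use three parameters $\eta,\epsilon,M$, which are chosen in this order. Set
\[\mathfrak e_0=|\partial_x^mv|^2+\frac{(\partial_x^mb)^2}{\Lambda N^2(y)+\eta^2},\qquad\mathfrak e_j=(\partial_x^{m-j}\partial_y^{j-1}\omega)^2+(\partial_x^{m-j}\partial_y^jb)^2\quad(1\leq j\leq m),\]
and $\mathfrak e=\sum_j\epsilon^j\mathfrak e_j$. Since $\partial_yv_2=-\partial_xv_1$ and $\partial_yv_1=\omega+\partial_xv_2$, one has $|\partial_x^{m-j}\partial_y^jV|^2\lesssim\mathfrak e_0+\dots+\mathfrak e_j$ pointwise. We define
\[\cE=\iint e^{-\Theta(x)}\mathfrak e\dd x\dd y+\|V\|_{L^2}^2,\qquad\Theta'=M/\cosh(\kappa_0x).\]

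Consider the quadratic terms of top order in ${\rm d}\cE/{\rm d}t$. The first ones come from the coupling terms $b\,\be_y$, $\partial_xb$ and $\Lambda N^2v_2$. In the equation for $\mathfrak e_0$, they cancel up to $2\eta^2\partial_x^mv_2\,\partial_x^mb/(\Lambda N^2+\eta^2)$, which is at most $\eta\,\mathfrak e_0$. In the equation for $\mathfrak e_j$, the forcing involves only $j-1$ derivatives in $y$, so that the contribution is at most $C_\eta\sqrt\epsilon\,\mathfrak e$. We choose $\eta$ and then $\epsilon$ so that these terms total at most $\gamma\mathfrak e/2$. The remaining terms of top order, apart from the pressure, contain a decaying coefficient and are bounded by $C_{\eta,\epsilon}e^{-\kappa_0|x|}\mathfrak e$. For $M$ large they are absorbed by the term $-(\bU\cdot\be_x)\Theta'\mathfrak e$, which comes from the transport of the weight.

The pressure appears only in the equation for $\mathfrak e_0$. After an integration by parts, it contributes $O(\|V\|_{H^m}\|\nabla p\|_{H^{m-1}})$. The field $\bU\cdot\nabla v-v\cdot\nabla\bU$ is divergence-free and tangent to the walls. Hence $\nabla p$ is the gradient part of $b\,\be_y-2v\cdot\nabla\bU-v\cdot\nabla v$, and $\|\nabla p\|_{H^{m-1}}\lesssim\|V\|_{H^{m-1}}+\|V\|_{H^m}^2$. Thus all other quadratic terms are $O(\|V\|_{H^m}\|V\|_{H^{m-1}})$, and we conclude by interpolation. The cubic terms are $O(\|V\|_{H^m}^3)$ by the usual commutator estimate.
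\end{proof}

\subsection{Bootstrap argument; proof of Theorem~\ref{T.nonlinear}}

Let $\gamma_m=\limsup_{t\to\infty}t^{-1}\log\|e^{t\mathcal A}\|_{H^m\to L^2}$. This sequence is non-increasing, and $\gamma_m\geq\Re\lambda$ because the eigenfunction is smooth. It therefore has a positive limit. Increasing $m$ if necessary, we can choose $\gamma>0$ with $\gamma<\gamma_m\leq\gamma_{m-1}<2\gamma$. By the uniform boundedness principle, there is a real $V_0\in H^m$ such that $e^{-\gamma t}\|e^{t\mathcal A}V_0\|_{L^2}$ is unbounded. Set
\[\Gamma(t)=\sup_{0\leq\tau\leq t}e^{\gamma(t-\tau)}\|e^{\tau\mathcal A}V_0\|_{L^2}.\]
Then $\Gamma(\tau)\leq e^{-\gamma(t-\tau)}\Gamma(t)$ for $\tau\leq t$, and there are times $t_n\to\infty$ with $\Gamma(t_n)=\|e^{t_n\mathcal A}V_0\|_{L^2}$.

Given a small $\vartheta>0$, let $V$ be the solution with initial data $\delta_nV_0$, where $\delta_n=\vartheta/\Gamma(t_n)\to0$. Assume that $\|V\|_{H^m}\leq K\delta_n\Gamma$ on an interval $[0,t]\subset[0,t_n]$. The nonlinear terms are $O(\|V\|_{H^m}^2)$ in $H^{m-1}$. Since $\gamma_{m-1}<2\gamma$, Duhamel's formula gives
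\begin{equation}\label{Duhamel}
\|V(t)-\delta_ne^{t\mathcal A}V_0\|_{L^2}\leq CK^2\delta_n^2\Gamma(t)^2 .
\end{equation}
If $CK^2\vartheta\leq1$, then $\|V\|_{L^2}\leq2\delta_n\Gamma$, and Lemma~\ref{L.energy} yields $\|V(t)\|_{H^m}^2\leq C(1+K^3\vartheta)\delta_n^2\Gamma(t)^2$. Choosing $K$ large and then $\vartheta$ small improves the assumption. The solution thus exists up to time $t_n$, and by~\eqref{Duhamel},
\[V(t_n)=\vartheta E_n+O(\vartheta^2)\quad\text{in }L^2,\qquad E_n=e^{t_n\mathcal A}V_0/\Gamma(t_n),\qquad\|E_n\|_{L^2}=1 .\]

It remains to see that this growth is not a translation. Fix $t_*$ with $e^{-\gamma t_*}\leq1/2$, so that $\|e^{-t_*\mathcal A}E_n\|_{L^2}\leq1/2$ for large $n$. The function $\partial_x(\bU,\bar b)$ is invariant under the group. For every $a\in\RR$ we therefore have
\[\tfrac12\leq\big\|(1-e^{-t_*\mathcal A})\big(E_n-a\,\partial_x(\bU,\bar b)\big)\big\|_{L^2}\leq C\|E_n-a\,\partial_x(\bU,\bar b)\|_{L^2}.\]
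If the translate of the wave by $x_0$ lies within distance $\vartheta$ of $(\bU,\bar b)+V(t_n)$, then $x_0=O(\vartheta)$, and this translate equals $(\bU,\bar b)+x_0\partial_x(\bU,\bar b)+O(\vartheta^2)$. The distance to the set of translates is thus at least $\min(\vartheta,\vartheta/(2C)-O(\vartheta^2))$, which is positive and independent of $n$ for small $\vartheta$. Theorem~\ref{T.nonlinear} is proved.

\appendix

\section{Weak bores}\label{S.bores}

We prove Proposition~\ref{P.bores} by monotone iteration. Given $\zeta(x)$, consider the problem
\[w_x-\tfrac12(q^2)_z+2\zeta\,\delta_{z_0}=0,\qquad Y=z\ \text{ on }\partial S .\]
Its linearization at $Y=z$ is a transmission problem for the Laplacian. By Schauder estimates and the implicit function theorem, if $\|\zeta\|_{C^{1/2}}$ is small, it has a unique small solution $Y$, and $\|\nabla(Y-z)\|_{C^{1/2}}\leq C\|\zeta\|_{C^{1/2}}$ in each layer. The constants are uniform for $s\leq1/2$. We set $T\zeta=Y(\cdot,z_0)-z_0$.

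The difference of two solutions satisfies a linear elliptic equation, so that $\zeta\mapsto Y$ preserves order by the maximum principle. This map commutes with translations, and it is continuous for local uniform convergence, by compactness and uniqueness. The constants $0$ and $s$ are fixed points of $T$, corresponding to $Y=z$ and $Y=W_\infty$.

Let $\zeta_+=s\min(1,(x+R+1)_+)$ and $\zeta_-=s\min(1,(x-R)_+)$. Consider the non-decreasing functions $\zeta$ with $\zeta_-\leq\zeta\leq\zeta_+$ and Lipschitz constant at most $Ks$. They satisfy $\|\zeta\|_{C^{1/2}}\lesssim s\sqrt K$. For $K$ large and then $s$ small, this set is invariant under the order-preserving map $\zeta\mapsto\max(\zeta_-,\min(\zeta_+,T\zeta))$. Iterating from $\zeta_-$ gives a fixed point $\zeta$. With $\eta=T\zeta$, we have $Y_x\geq0$, $\zeta\leq\eta$ for $x\leq R$, and $\zeta\geq\eta$ for $x\geq-R$.

Multiplying the equation by $Y_x$ shows that the flow force
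\[\mathcal S(x)=\int_0^2\frac{1-Y_x^2}{2Y_z}\dd z-1-\eta^2\qquad\text{satisfies}\qquad\mathcal S'=2(\zeta-\eta)\eta' .\]
It vanishes at $\pm\infty$. Hence $\mathcal S\leq0$, $\mathcal S$ is constant on $[-R,R]$, and $\int|\zeta-\eta|\eta'\dd x=|\mathcal S(0)|$. By the Cauchy-Schwarz inequality in each layer,
\[\mathcal S\geq\frac{\eta^2(s-\eta)^2}{1-(s-\eta)^2}-\int_0^2\frac{Y_x^2}{2Y_z}\dd z .\]
Since $Y$ is bounded, monotone in $x$ and Lipschitz, $\iint Y_x^2$ is bounded independently of $R$. Therefore $\int\eta^2(s-\eta)^2\dd x\leq C$ and $|\mathcal S(0)|\leq C/R$.

We translate so that $\eta(0)=s/2$, and let $R\to\infty$ along a subsequence. In the limit, $\eta=T\zeta$ is monotone with limits $0$ and $s$, and $(\zeta-\eta)\eta'=0$. The function $Y_x$ is a nonzero, non-negative supersolution of an elliptic equation, hence positive in $S$. Thus $\zeta=\eta$, and $Y$ solves~\eqref{steady}. Its smoothness in each layer follows from Schauder estimates, and its limits at $\pm\infty$ follow from the continuity of $\zeta\mapsto Y$. It is therefore a bore.

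\end{document}
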